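# On the Optimality of Greedy for Combinatorial Public Projects with Submodular Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract**

Two players each hold a monotone submodular function on $m$ items, and want to choose $s$ items that maximize the sum of the two functions. The greedy algorithm gives a $(1-\frac1e)$-approximation. We prove that any constant improvement requires $2^{\Omega(m)}$ bits of communication. This determines the optimal approximation ratio for combinatorial public projects with submodular valuations in the communication model, for every number of players $k\ge2$. The previous hardness factors, due to Dobzinski and Vondrák, were $\frac78$ for two players and $\frac34$ for many players.

More generally, if $k$ players may choose $ts$ items and compete with the best set of $s$ items, the threshold is exactly $\max\{1-e^{-t},t/k\}$. The proof uses *peak-valley submodular functions*, in which each of exponentially many sets can be declared, independently, to be nearly optimal or nearly worthless. We also obtain tight bounds for bounded curvature and for the egalitarian objective, and we improve the communication hardness of max-min allocation from $1-\frac1{2e}$ to $\frac12$.

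## 1 Introduction

The Combinatorial Public Projects problem (CPP) [19] has $k$ players, a set $M$ of $m$ items, and a budget $s$. Player $i$ holds a non-decreasing valuation $v_i:2^M\to\mathbb R_+$ with $v_i(\emptyset)=0$. We seek one set $S$ of at most $s$ items, enjoyed by everyone, that maximizes the welfare $\sum_i v_i(S)$. For submodular valuations this is the classical problem of submodular maximization under a cardinality constraint, with the objective divided among the players. The greedy algorithm gives a $(1-1/e)$-approximation [16].

There are two classical reasons why greedy is hard to beat. Nemhauser and Wolsey [15] showed that polynomially many value queries cannot do better. Feige [10] showed that doing better is NP-hard for coverage functions. The latter result extends to many players with demand oracles [7], and even with constant-size valuations [9].

Neither reason applies if the players know their own valuations, can compute without limit, and can send arbitrary messages. This is the *communication model* of Nisan and Segal [17, 18]. The hard functions of [15] have short descriptions, which a player can simply announce. Coverage functions have polynomial-size $(1+\epsilon)$-approximate descriptions [3]. Stronger access can also help substantially: one player can find an optimal set alone, and demand queries to a single submodular function give an $(\frac89-\epsilon)$-approximation [4].

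Dobzinski and Vondrák [9] gave the first constant-factor communication lower bounds for submodular CPP, welfare maximization and max-min allocation. Their aim was hardness that holds whichever oracle is used. For CPP they proved that beating $\frac78$ with two players, or $\frac34$ with many players, requires exponential communication. This left open whether some form of access to the valuations allows one to beat greedy.

(The lower bounds of [2, 12] concern a different distributed setting, in which the items, rather than the objective, are divided among the players.)

### 1.1 Our Main Result: The Communication Threshold for Public Projects

We show that greedy is optimal as soon as there is a second player.

**Theorem 1.1.** *For every constant $\epsilon>0$, a $(1-\frac1e+\epsilon)$-approximation for CPP with two submodular players requires $2^{\Omega(m)}$ bits of communication, even for randomized protocols with any number of rounds.*

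Adding players with zero valuations extends the theorem to all $k\ge2$. Thus $1-1/e$ is optimal for every oracle that returns polynomially many bits about one player's valuation. In particular, a demand oracle for $v_1+v_2$ gives a ratio of almost $\frac89$, while demand oracles for $v_1$ and for $v_2$ give no constant improvement over value queries.

Theorem 1.1 is a special case of a complete tradeoff. A *$(t,\alpha)$-approximation* outputs at most $ts$ items, whose welfare is at least $\alpha$ times that of the best $s$ items. There are two obvious protocols: run greedy for $ts$ steps, or let each player spend a $1/k$ share of the budget. The better of the two is optimal. Define

$$\rho(k,t)=\max\{1-e^{-t},\ t/k\}.$$

**Theorem 1.2.** *Fix $k\ge2$, $0<t<k$ and $\epsilon>0$. For CPP with $k$ submodular players:*

1. *There is a $(t,\rho(k,t)-\frac1s)$-approximation with polynomial communication.*
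2. *There are constants $C,\gamma>0$ such that, for all $s\ge C$ and $m\ge Cs$, every randomized $(t,\rho(k,t)+\epsilon)$-approximation uses at least $\binom ms^{\gamma}$ bits.*

So throughout this range of budgets, improving on the obvious protocols costs a fixed power of exhaustive search.

### 1.2 Our Techniques

We use the framework of Nisan [17]. We fix exponentially many nearly disjoint sets $A_1,\dots,A_T$ of size $s$, and encode an input to Set Disjointness in their values. Balcan and Harvey [5] constructed submodular functions that are unusually *low* on any chosen subfamily. The multi-peak functions of [9] are unusually *high* on any chosen subfamily. We need both effects in one function, at essentially full strength:

- a *peak* $A_r$ has value almost $1$;
- a *valley* $A_r$ has value almost $0$;
- a set of size $s$ that meets every $A_r$ only slightly has value about $1-1/e$.

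A player makes $A_r$ a peak if $r$ belongs to his input, and a valley otherwise. If the inputs are disjoint, each player's peaks are valleys for everyone else. Spending any part of the budget on a peak then costs the others at least as much as its owner gains, up to a small error. This is why two players suffice.

| Problem | Approximation | CC hardness in [9] | CC hardness here |
|---|---|---|---|
| CPP, 2 players | $1-1/e$ | $7/8$ | $1-1/e$ |
| CPP, many players | $1-1/e$ | $3/4$ | $1-1/e$ |
| CPP with $ts$ items | $\rho(k,t)$ | – | $\rho(k,t)$ |
| CPP with curvature $c$ | $1-c/e$ | – | $1-c/e$ |
| egalitarian CPP, fixed $k$ | $1-1/e$ | – | $1-1/e$ |

Figure 1: Results for public projects with submodular valuations, up to arbitrarily small additive terms. "CC hardness" is a ratio that cannot be exceeded with subexponential communication.

The difficulty is to preserve submodularity. In [9] the peaks occupy disjoint regions of the cube, so a set is affected by at most one of them. To reach $1-1/e$, we let each peak take effect once a small fraction of it is present, as does the single hidden set in the value-query bounds of [15, 14]. Many peaks and valleys then act at once, and items in their intersections can violate monotonicity and submodularity. We cannot discard these items in advance, since a typical item lies in exponentially many sets $A_r$.

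We instead use a *mask* that depends on the set being evaluated. It gradually switches off an item when two of the sets containing it become significant. Few items are masked, so most of the resulting errors are tiny. The mask also creates some large second derivatives. However, adding items can only switch other items off, so these terms have the sign that submodularity requires.

### 1.3 Other Results

**Curvature and fairness.** A valuation has *curvature* at most $c$ if $v(M)-v(M\setminus\{u\})\ge(1-c)v(\{u\})$ for every item $u$. For such valuations, value queries give a $(1-c/e-\epsilon)$-approximation [20]. In *egalitarian CPP* the objective is $\min_i v_i(S)$. For fixed $k$, value queries give a $(1-1/e-\epsilon)$-approximation [8]. Both algorithms are optimal in the communication model.

**Theorem 1.3.** *Fix $k\ge2$, $c\in(0,1]$ and $\epsilon>0$. With $k$ submodular players, each of the following requires $2^{\Omega(m)}$ bits of communication: a $(1-\frac ce+\epsilon)$-approximation for CPP with curvature at most $c$, and a $(1-\frac1e+\epsilon)$-approximation for egalitarian CPP.*

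**Max-min Allocation.** Here the players receive disjoint sets $S_i$, and the objective is $\min_i v_i(S_i)$. The communication hardness in [9] is $1-\frac1{2e}$. We improve it, although our proof needs a growing number of players and theirs does not.

**Theorem 1.4.** *For every constant $\epsilon>0$, a $(\frac12+\epsilon)$-approximation for Max-min Allocation with submodular valuations requires $2^{m^{\Omega(1)}}$ bits of communication.*

We do not determine the threshold for welfare maximization in combinatorial auctions, the third problem studied in [9]. That threshold is strictly above $1-1/e$ [11], so Theorem 1.1 shows that public goods are strictly harder than private goods in the communication model.

**Organization.** Section 2 contains preliminaries, and Section 3 constructs the valuations. Section 4 proves Theorems 1.1–1.3. Section 5 proves Theorem 1.4.

## 2 Preliminaries

A set function $f$ is monotone and submodular if and only if, for all $S$ and all distinct $u,v\notin S$,

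$$f(S+u)\ge f(S),\qquad f(S+u)+f(S+v)\ge f(S)+f(S+u+v). \tag{1}$$

Suppose that $f(S)=F(\mathbf 1_S)$ for a twice continuously differentiable function $F$. By integration, (1) holds if $F$ has non-negative first derivatives and non-positive second derivatives on the corresponding face of $[0,1]^M$. Monotonicity and submodularity on a face are preserved by taking the minimum with a constant.

Players communicate by broadcast and may use public randomness. The cost of a protocol is its worst-case number of bits. A randomized protocol need only attain its approximation ratio in expectation. For upper bounds we assume, as usual, that values have polynomial bit length.

In Set Disjointness, player $i$ holds $X_i\subseteq[T]$. In a *YES instance* some index belongs to every $X_i$. In a *NO instance* the sets $X_i$ are pairwise disjoint.

**Theorem 2.1** ([13] for $k=2$, [1] in general). *Distinguishing YES instances from NO instances with error probability at most $1/3$ requires $\Omega(T/k^4)$ bits.*

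We write $(a)_+=\max\{a,0\}$. We also use the smooth step

$$\sigma(a)=\begin{cases}0&a\le0,\\ 10a^3-15a^4+6a^5&0\le a\le1,\\ 1&a\ge1.\end{cases}$$

It is twice continuously differentiable, with $0\le\sigma'\le2$ and $|\sigma''|\le6$. Both derivatives vanish outside $(0,1)$.

## 3 Construction of Peak-Valley Submodular Valuations

Fix an accuracy parameter $0<\theta\le1/20$, and let $\delta=\theta^{25}$.

**Definition 3.1.** *Sets $A_1,\dots,A_T\subseteq M$ are* nearly disjoint *if $|A_r|=s$ for every $r$, and $|A_r\cap A_{r'}|\le\delta s$ whenever $r\ne r'$.*

Fix such a family. For $y\in[0,1]^M$, define

$$\mu(y)=\frac1s\sum_{u\in M}y_u,\qquad x_r(y)=\frac1s\sum_{u\in A_r}y_u .$$

We use the scaled derivatives $D_u=s\,\partial/\partial y_u$. Thus $D_u\mu=1$ and $D_ux_r=\mathbf 1[u\in A_r]$.

Our valuation will have the form $1-e^{-\Psi}$. This function has non-negative first derivatives and non-positive second derivatives exactly when

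$$D_u\Psi\ge0\quad\text{and}\quad D_uD_v\Psi\le D_u\Psi\cdot D_v\Psi\qquad\text{for all }u,v. \tag{2}$$

For a single set $A_r$ we could take $\Psi=\mu+\psi(x_r)$, with any profile $\psi$ satisfying $\psi'\ge-1$ and $\psi''\le(1+\psi')^2$. We use two such profiles, one for peaks and one for valleys. For $z\in[0,1]$, let

$$\lambda(z)=\int_0^z\sigma\Big(\frac a{2\theta}-1\Big)da,\qquad \psi_+(z)=\int_0^z\frac{\lambda(a)}{1-\lambda(a)}\,da,\qquad \psi_-(z)=-\lambda(z).$$

The function $\lambda$ is a soft threshold. It satisfies

$$(z-4\theta)_+\le\lambda(z)\le(z-2\theta)_+,\qquad 0\le\lambda'\le1,\qquad 0\le\lambda''\le1/\theta,$$

and $\lambda'(z)=1$ for $z\ge4\theta$.

**Proposition 3.2.** *Each $\psi\in\{\psi_+,\psi_-\}$ is twice continuously differentiable, vanishes on $[0,2\theta]$, and satisfies*

$$0\le1+\psi'\le\theta^{-1},\qquad|\psi''|\le\theta^{-2},\qquad\psi''\le(1+\psi')^2. \tag{3}$$

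*In addition,*

$$1+\psi_+(1)\ge\ln\frac1{4\theta},\qquad \psi_+(z)\le-\ln(1-\lambda(z))-\lambda(z)+3\theta z. \tag{4}$$

*Proof.* For $\psi_-$, (3) follows from the bounds on $\lambda'$ and $\lambda''$. For $\psi_+$, it follows from

$$1+\psi_+'=\frac1{1-\lambda},\qquad\psi_+''=\frac{\lambda'}{(1-\lambda)^2},\qquad 1-\lambda\ge2\theta .$$

Next,

$$1+\psi_+(1)=\int_0^1\frac{da}{1-\lambda(a)}\ge\int_0^1\frac{da}{1+4\theta-a}\ge\ln\frac1{4\theta}.$$

Finally, the derivative of $\psi_++\ln(1-\lambda)+\lambda$ is $(1-\lambda')\lambda/(1-\lambda)$. This is zero for $z\ge4\theta$, and at most $2\theta/(1-2\theta)\le3\theta$ otherwise. Integrating from $0$ completes the proof. □

We now combine the profiles over the whole family. The *mask* of an item $w$ is

$$\omega_w(y)=1-\sigma\big(h_w(y)-1\big),\qquad\text{where}\qquad h_w(y)=\sum_{r:\,w\in A_r}\sigma\Big(\frac{x_r(y)}\theta-1\Big).$$

Define the masked point $\tilde y$ by $\tilde y_w=y_w\,\omega_w(y)$, and let $z_r(y)=x_r(\tilde y)$. Note that $0\le z_r\le x_r\le1$.

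**Definition 3.3** (Peak-Valley Valuation). *Given $X\subseteq[T]$, let $\psi_r=\psi_+$ for $r\in X$, and $\psi_r=\psi_-$ for $r\notin X$. Define*

$$\Psi_X(y)=\theta\mu(y)+\mu(\tilde y)+\sum_{r=1}^T\psi_r(z_r(y)),\qquad f_X(S)=\min\big\{1-\theta,\ 1-e^{-\Psi_X(\mathbf 1_S)}\big\}.$$

The mask and the quantities $z_r$ do not depend on $X$. At a point $y$, we call $A_r$ *heavy* if $x_r>\theta$, and *active* if $z_r>2\theta$. Every active set is heavy. If $A_r$ is inactive, then $\psi_r$, $\psi_r'$ and $\psi_r''$ all vanish at $z_r$.

**Proposition 3.4.** *At every point $y\in[0,1]^M$:*

1. *$D_u\omega_w\le0$ for all $u,w$.*
2. *If $w$ lies in two active sets, then $\omega_w$ and its first and second derivatives vanish.*
3. *$\sum_{r\ \mathrm{active}}z_r\le\mu(\tilde y)\le\mu(y)$.*
4. *If $\mu(y)\le2\theta^{-2}$, then at most $3\theta^{-3}$ sets are heavy, and for all $u,v$,*
$$\frac1s\sum_w|D_u\omega_w|\le\theta^8,\qquad\frac1s\sum_w|D_uD_v\omega_w|\le\theta^8 .$$

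*Proof.* Part 1 holds because $\sigma$ is non-decreasing. For part 2, an active set has $x_r>2\theta$, so it contributes $1$ to $h_w$. Hence $h_w-1\ge1$, where $\sigma=1$ and $\sigma'=\sigma''=0$. Part 3 follows, since an item with $\tilde y_w>0$ lies in at most one active set.

For part 4, put $n=3\theta^{-3}$. Suppose that $\ell=\lceil n\rceil\le4\theta^{-3}$ sets were heavy. Inclusion–exclusion would give

$$\mu(y)\ge\ell\theta-\binom\ell2\delta\ge3\theta^{-2}-8\theta^{19}>2\theta^{-2}.$$

So at most $n$ sets are heavy. Only heavy sets contribute to $h_w$ or its derivatives. Therefore $|D_uh_w|\le2n/\theta$ and $|D_uD_vh_w|\le6n/\theta^2$, and the chain rule gives

$$|D_u\omega_w|\le\frac{4n}\theta,\qquad|D_uD_v\omega_w|\le6\Big(\frac{2n}\theta\Big)^2+\frac{12n}{\theta^2}\le\frac{36n^2}{\theta^2}.$$

If $w$ lies in at most one heavy set, then $h_w\le1$, and these derivatives are zero. At most $n^2\delta s$ items lie in two heavy sets. Both sums are therefore at most $36n^4\delta/\theta^2=2916\,\theta^{11}\le\theta^8$. □

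**Lemma 3.5.** *For every nearly disjoint family and every $X\subseteq[T]$, the function $f_X$ is monotone and submodular, and $f_X(\emptyset)=0$.*

*Proof.* Write $\Psi=\Psi_X$. Clearly $\Psi(0)=0$. We first prove (2) at every point $y$ with $\mu(y)\le2\theta^{-2}$. Let

$$a_w=1+\sum_{r:\,w\in A_r}\psi_r'(z_r).$$

If $w$ lies in at most one active set, then $0\le a_w\le1/\theta$ by (3). Otherwise, $\omega_w$ and its derivatives vanish. Below, $a_w$ is always multiplied by $\omega_w$ or by one of its derivatives, so we may use the bound $0\le a_w\le1/\theta$ throughout.

The chain rule gives

$$D_u\Psi=\theta+a_u\omega_u+\frac1s\sum_wa_wy_w\,D_u\omega_w .$$

By Proposition 3.4, the last sum has absolute value at most $\theta^7$. Hence

$$D_u\Psi\ge a_u\omega_u+0.9\,\theta>0. \tag{5}$$

Differentiating again,

$$D_uD_v\Psi=\sum_{r\ \mathrm{active}}\psi_r''(z_r)\,D_uz_r\,D_vz_r\;+\;\big(a_uD_v\omega_u+a_vD_u\omega_v\big)\;+\;\frac1s\sum_wa_wy_w\,D_uD_v\omega_w . \tag{6}$$

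The middle term may be large in absolute value, but it is non-positive by part 1 of Proposition 3.4. The last term is at most $\theta^7$.

For the first term, we have

$$D_uz_r=\mathbf 1[u\in A_r]\,\omega_u+\frac1s\sum_{w\in A_r}y_w\,D_u\omega_w ,$$

where the sum has absolute value at most $\theta^8$. So $D_uz_r\,D_vz_r$ is within $3\theta^8$ of $\mathbf 1[u,v\in A_r]\,\omega_u\omega_v$. There are at most $3\theta^{-3}$ active sets, and $|\psi_r''|\le\theta^{-2}$. The first term of (6) is thus at most

$$\omega_u\omega_v\sum_{r\ \mathrm{active}:\ u,v\in A_r}\psi_r''(z_r)\;+\;9\theta^3 .$$

If $\omega_u\omega_v>0$, then each of $u,v$ lies in at most one active set. In that case the sum is either empty, or consists of one term $\psi_r''(z_r)\le(1+\psi_r'(z_r))^2=a_ua_v$. In all cases we obtain

$$D_uD_v\Psi\le(a_u\omega_u)(a_v\omega_v)+9\theta^3+\theta^7\le(a_u\omega_u)(a_v\omega_v)+\tfrac12\theta^2 .$$

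By (5), $D_u\Psi\cdot D_v\Psi\ge(a_u\omega_u)(a_v\omega_v)+0.81\,\theta^2$. This proves (2).

Now consider (1) for a set $S$. If $|S|<\theta^{-2}s$, the relevant face of the cube lies in the region $\mu\le2\theta^{-2}$. There $1-e^{-\Psi}$ is monotone and submodular, and so is its truncation at $1-\theta$.

For larger sets, note that $\psi_r(z)\ge-z$. Part 3 of Proposition 3.4 then gives $\Psi(y)\ge\theta\mu(y)$ on the whole cube. If $|S|\ge\theta^{-2}s$, it follows that $e^{-\Psi(\mathbf 1_S)}\le e^{-1/\theta}\le\theta$. So $f_X$ equals $1-\theta$ on $S$ and all its supersets, and (1) holds with equality. □

**Claim 3.6.** *If $r\in X$, then $f_X(A_r)\ge1-4\theta$. If $r\notin X$, then $f_X(A_r)\le5\theta$.*

*Proof.* At $y=\mathbf 1_{A_r}$, every $r'\neq r$ has $x_{r'}\le\delta$. So $A_r$ is the only heavy set, nothing is masked, and $\Psi_X(y)=\theta+1+\psi_r(1)$. For a peak, this is at least $\ln\frac1{4\theta}$ by (4). For a valley, it is $\theta+1-\lambda(1)\le5\theta$. □

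**Remark.** The construction does not rely on high numerical precision. With $\beta=\theta/m^2$, add $\beta(2m|S|-|S|^2)$ to $f_X(S)$. The two inequalities in (1) then have slack at least $\beta$ and $2\beta$, so they survive rounding every value down to a multiple of $\beta/2$. Each value changes by at most $\theta$ and can be written with $O(\log(m/\theta))$ bits. In particular, our lower bounds apply to algorithms that make exact value queries.

## 4 Combinatorial Public Projects

Given an instance $(X_1,\dots,X_k)$ of Set Disjointness, let player $i$ have the valuation $v_i=f_{X_i}$. Write $W(S)=\frac1k\sum_iv_i(S)$ for the average value. Claim 3.6 immediately handles YES instances.

**Claim 4.1.** *In a YES instance, some set $S$ of size $s$ has $v_i(S)\ge1-4\theta$ for every player $i$.*

**Lemma 4.2.** *Let $0<t\le k$. In a NO instance, every set $S$ with $|S|\le ts$ satisfies $W(S)\le\rho(k,t)+2\theta$.*

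*Proof.* Let $y=\mathbf 1_S$, $\lambda_r=\lambda(z_r(y))$ and $\Lambda=\sum_r\lambda_r$. These numbers are the same for all players. Only active sets have $\lambda_r>0$, so $0\le\Lambda\le t$ by part 3 of Proposition 3.4.

Apply (4) to the active peaks of player $i$. The error terms $3\theta z_r$ sum to at most $3\theta t$, and so

$$\Psi_{X_i}(y)\le4\theta t+t-\Lambda-\sum_{r\in X_i}\ln(1-\lambda_r).$$

It follows that

$$1-v_i(S)\ \ge\ e^{-4\theta t}\,e^{\Lambda-t}\prod_{r\in X_i}(1-\lambda_r)\ \ge\ e^{-4\theta t}\,e^{\Lambda-t}\Big(1-\sum_{r\in X_i}\lambda_r\Big).$$

Since the sets $X_i$ are disjoint, averaging over the players gives

$$1-W(S)\ge e^{-4\theta t}\,e^{\Lambda-t}\Big(1-\frac\Lambda k\Big).$$

The function $e^{\Lambda-t}(1-\Lambda/k)$ increases up to $\Lambda=k-1$ and decreases afterwards. Its minimum on $[0,t]$ is therefore at an endpoint, and equals $\min\{e^{-t},1-t/k\}=1-\rho$, where $\rho=\rho(k,t)$. Thus

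$$W(S)\le1-(1-4\theta t)(1-\rho)\le\rho+4\theta te^{-t}\le\rho+2\theta. \qquad\square$$

### 4.1 Communication complexity of CPP

We need a large nearly disjoint family. The usual random construction provides one.

**Lemma 4.4.** *Suppose that $m\ge9s/\delta^2$, and let $q=\lfloor m/s\rfloor$. Then there is a nearly disjoint family with $T=\lfloor q^{\delta s/4}\rfloor$.*

*Proof.* Take $s$ disjoint blocks of $q$ items. Form each $A_r$ by choosing one uniformly random item from every block, independently. Let $b=\lfloor\delta s\rfloor+1$. Since $q\ge(e/\delta)^2$, the probability that two given sets share at least $b$ items is at most

$$\binom sb q^{-b}\le\Big(\frac e{\delta q}\Big)^b\le q^{-\delta s/2}.$$

There are fewer than $q^{\delta s/2}$ pairs, so the union bound finishes the proof. □

*Proof of Theorem 1.2, part 2.* Let $\rho=\rho(k,t)<1$. We may assume $\epsilon\le1-\rho$. Set $\theta=\epsilon/20$, and use the family of Lemma 4.4. Suppose that a $(t,\rho+\epsilon)$-approximation protocol uses $B$ bits.

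To solve Set Disjointness, the players run the protocol on $f_{X_1},\dots,f_{X_k}$. Each then announces his value for the output $S$, rounded down to a multiple of $\theta$. They accept if the announced average exceeds $\rho+2\theta$.

By Lemma 4.2, they never accept a NO instance. In a YES instance, Claim 4.1 gives

$$\mathbb E[W(S)]\ge(\rho+\epsilon)(1-4\theta)\ge\rho+16\theta .$$

Since $W\le2$, we have $W(S)\ge\rho+8\theta$ with probability at least $4\theta$, and in that event they accept. With $\lceil1/\theta\rceil$ independent repetitions, the error probability is below $1/3$. Theorem 2.1 now implies

$$\lceil1/\theta\rceil\,\big(B+O(k\log(1/\theta))\big)=\Omega(T/k^4).$$

For $s$ at least a sufficiently large constant, this gives $B\ge q^{\delta s/8}$. Finally, $\binom ms\le(em/s)^s\le q^{2s}$, so $B\ge\binom ms^{\delta/16}$. □

*Proof of Theorem 1.1.* We have $\rho(2,1)=1-1/e$. Apply Theorem 1.2 with $s=\lfloor m/C\rfloor$, for which $\binom ms=2^{\Omega(m)}$. □

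### 4.2 Matching protocols

*Proof of Theorem 1.2, part 1.* Let $O$ be an optimal set of size $s$. Running greedy on $\sum_iv_i$ for $\lfloor ts\rfloor$ steps takes polynomially many value queries. By [16], it obtains at least a fraction

$$1-(1-1/s)^{\lfloor ts\rfloor}\ge1-e^{-t}-1/s$$

of the welfare of $O$.

Alternatively, each player announces his best set of $b=\lfloor ts/k\rfloor$ items, and we output the union. By submodularity, a uniformly random $b$-subset of $O$ has expected value at least $\frac bs v_i(O)$ for player $i$. So the union obtains at least a fraction $b/s\ge t/k-1/s$. We use the protocol with the better guarantee. □

### 4.3 Curvature and the egalitarian objective

*Proof of Theorem 1.3.* We take $t=1$, so that $\rho(k,1)=1-1/e$ for all $k\ge2$. The reduction in Section 4.1 uses three bounds on the objective. It is at least $1-4\theta$ on some feasible set in a YES instance. It is at most $\rho+2\theta$ on all feasible sets in a NO instance. It never exceeds $2$ on a feasible set.

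For egalitarian CPP, these bounds follow from Claim 4.1 and Lemma 4.2, because the minimum value is at most the average.

For curvature $c$, take $s\ge1/\theta$ and give player $i$ the valuation

$$v_i(S)=c\,f_{X_i}(S)+(1-c)(1+\theta)\frac{|S|}s .$$

No set is heavy at a singleton, so $f_{X_i}(\{u\})\le(1+\theta)/s$. Hence $v_i(\{u\})\le(1+\theta)/s$, while every marginal value of $v_i$ is at least $(1-c)(1+\theta)/s$. So the curvature is at most $c$.

Feasible sets have value at most $1+\theta$. In a YES instance the optimal average value is at least $1-4\theta$. In a NO instance it is at most

$$c\,(1-1/e+2\theta)+(1-c)(1+\theta)\le1-c/e+2\theta .$$

The same reduction applies with $\rho=1-c/e$. □

## 5 Max-min Allocation

We add players with publicly known additive valuations. They force two submodular players, Alice and Bob, to receive subsets of copies of the same set $A_r$. The gadget, in which a player needs one large item or two items of half the value, is of the kind used to prove NP-hardness for additive valuations [6].

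*Proof of Theorem 1.4.* Let $\theta=1/20$, let $q$ be a large prime, and put $U=\mathbb F_q^2$ and $s=q$. Let $A_1,\dots,A_T\subseteq U$ be the graphs of the polynomials of degree at most $\delta q$. These sets are nearly disjoint, and $T\ge q^{\delta q}$.

Membership in this family can be decided in time polynomial in $q$. So there is a CNF formula of polynomial size, in variables $(\xi_u)_{u\in U}$ and auxiliary variables, with the following property: an assignment to $\xi$ extends to a satisfying assignment if and only if $\xi=\mathbf 1_{A_r}$ for some $r$.

Give each $\xi_u$ two additional positive occurrences, outside the clauses, one for Alice and one for Bob. Then replace the occurrences of each variable by distinct copies, and force these copies to be equal by a cycle of implications. Every literal now has one or two occurrences.

There is one item for each occurrence, and one *token* for each variable. The players are as follows.

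- Each literal has an additive player. He values the token of his variable at $1$. His own occurrence items have equal values that sum to $1$.
- Each clause has an additive player, who values each occurrence item in the clause at $1$.
- Alice and Bob each identify their own occurrence items with $U$. Their valuations on these items are $\frac54f_{X_1}$ and $\frac54f_{X_2}$.

All other items are worthless to the player concerned. The numbers of items and players are polynomial in $q$. By Claim 3.6, Alice and Bob value their peaks at $1$ or more, and their valleys at $5/16$ or less.

In a YES instance, take $r\in X_1\cap X_2$ and a satisfying assignment with $\xi=\mathbf 1_{A_r}$. Give each true literal its token, and each false literal its occurrence items. Each clause can then take an occurrence of a true literal, and Alice and Bob can take their copies of $A_r$. Every player receives value at least $1$.

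Conversely, suppose that every player receives more than $1/2$. For each variable, choose a literal player who does not hold the token, and declare that literal false. This player must hold all of his occurrence items. Each clause player holds some occurrence item of his clause, which must therefore belong to a true literal. So the assignment is satisfying, and $\xi=\mathbf 1_{A_r}$ for some $r$. The useful items held by Alice and Bob also belong to true literals, so they lie in their copies of $A_r$. By monotonicity, $A_r$ is a valley for neither of them. Thus $r\in X_1\cap X_2$.

The optimum is therefore at least $1$ in a YES instance, and at most $1/2$ in a NO instance. It never exceeds $5/4$. As in Section 4.1, $O(1/\epsilon)$ runs of a $(\frac12+\epsilon)$-approximation protocol decide Set Disjointness, if after each run every player announces whether his value exceeds $1/2$. By Theorem 2.1, the protocol uses $2^{\Omega(q)}=2^{m^{\Omega(1)}}$ bits. □
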